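\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Av}{{\rm Av}}
\newcommand{\PP}{{\cal P}}
\newcommand{\CC}{{\cal C}}
\newcommand{\TT}{{\cal T}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\newcommand\qed{\hfill$\square$\medskip}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{On the de Almeida--Thouless line in the $K$-sat model.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether the stability condition of de Almeida and Thouless describes exactly the region where the free energy of the random $K$-sat model is given by the replica symmetric formula. For $K=2$ we prove that it does everywhere outside a bounded rectangle of parameters. This includes all low temperatures, where the transition takes place at connectivity $1+\Theta(1/\beta)$. For $K=3,4$ we prove the same at high temperature and at large connectivity. For every $K\geq 5$ we show that the formula can fail in the stable region.
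\end{abstract}

\section{Introduction}

Talagrand \cite{TKsat} established the replica symmetric formula for the random $K$-sat model at high temperature, and Panchenko \cite{P} proved it in the larger region (\ref{old}) below. Neither region reaches a phase transition. In this paper we will look for the exact boundary. The natural candidate is the line where the replica symmetric solution loses its linear stability, an idea that goes back to de Almeida and Thouless \cite{AT}. The difficulty is that a discontinuous transition may occur first, and we will see that whether it does depends on $K$.

Fix an integer $p=K\geq 2$, a connectivity $\alpha>0$ and an inverse temperature $\beta>0$, and set
$$
d=p\alpha,\qquad D=(p-1)p\alpha,\qquad b=\beta/2,\qquad \kappa=1-e^{-\beta}.
$$
Given independent symmetric signs $J_1,\ldots,J_p$, define a random function on $[-1,1]^p$ by
$$
\theta(z_1,\ldots,z_p)=\log\Bigl(1-\kappa\prod_{j\leq p}\frac{1+J_jz_j}{2}\Bigr),
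$$
and let $(\theta_k)$ be its independent copies. The free energy of the model is
$$
F_N=\frac1N\,\e\log\sum_{\sigma\in\{-1,1\}^N}\exp\sum_{k\leq M}\theta_k(\sigma_{i_{1,k}},\ldots,\sigma_{i_{p,k}}),
$$
where $M$ is Poisson with mean $\alpha N$ and the indices are independent and uniform on $\{1,\ldots,N\}$. For a probability measure $\zeta$ on $[-1,1]$, let $z_j, z_{j,k}$ be i.i.d. with law $\zeta$, let $n$ be Poisson with mean $d$, and let
\begin{equation}
Z=\Av\exp\sum_{k\leq n}\theta_k(z_{1,k},\ldots,z_{p-1,k},\eps),
\label{Z}
\end{equation}
where $\Av$ averages over $\eps=\pm1$. The replica symmetric functional is
$$
\PP(\zeta)=\log2+\e\log Z-(p-1)\alpha\,\e\theta(z_1,\ldots,z_p),
$$
and the replica symmetric formula is the statement
\begin{equation}
\lim_{N\to\infty}F_N=\inf_\zeta\PP(\zeta).
\label{RS}
\end{equation}
The main theorem of \cite{P} says that (\ref{RS}) holds if
\begin{equation}
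\min(4\beta,1)(p-1)p\alpha<1.
\label{old}
\end{equation}

To state the stability condition, write $\theta(z_1,\ldots,z_{p-1},\eps)=u\eps-|u|$ for $\eps=\pm1$, where the \emph{message} $u\in[-b,b]$ is given by
\begin{equation}
u=\frac{J_p}{2}\log(1-\kappa P),\qquad P=\prod_{j<p}y_j,\qquad y_j=\frac{1+J_jz_j}{2}.
\label{u}
\end{equation}
Let $T(\zeta)$ be the law of $\tanh\sum_{k\leq n}u_k$, where $u_k$ are the messages of the clauses in (\ref{Z}). By Schauder's theorem, $T$ has a fixed point. Given a fixed point $\zeta$, let $\tanh h$ have law $\zeta$. Let $\varphi(x)$ be the message (\ref{u}) with $z_1=\tanh x$ and with the other inputs drawn from $\zeta$, independently of $h$. We define an operator on $C[-b,b]$ and its spectral radius by
\begin{equation}
Lf(x)=D\,\e\,\varphi'(x+h)^2f\bigl(\varphi(x+h)\bigr),\qquad
\lambda=\lambda(\zeta)=\lim_{r\to\infty}\|L^r1\|_\infty^{1/r}.
\label{L}
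\end{equation}
We call $\zeta$ \emph{stable} if $\lambda(\zeta)\leq1$. We say that \emph{the AT criterion is exact} at $(\alpha,\beta)$ if
$$
\text{(\ref{RS}) holds}\quad\Longleftrightarrow\quad T\text{ has a stable fixed point},
$$
and $\lim F_N=\PP(\zeta)$ for every stable fixed point $\zeta$. Our first result is about $2$-sat.

\begin{theorem}\label{Th1}
Let $p=2$. There exist $\alpha_0,\beta_1<\infty$ such that the AT criterion is exact for all
$$
(\alpha,\beta)\notin(1,\alpha_0)\times(1/2,\beta_1).
$$
Moreover, there exist $c,C>0$ such that, for $\beta\geq\beta_1$, the formula (\ref{RS}) holds if $\alpha\leq1+c/\beta$ and fails if $\alpha\geq1+C/\beta$.
\end{theorem}
This covers both ends of the critical line. At the low temperature end the average degree tends to $2$ and the cavity fields have heavy tails, so no Gaussian approximation is available. For longer clauses there is a dichotomy.

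\begin{theorem}\label{Th2}
For each $p\geq 2$ there exist $\alpha_0,\beta_0\in(0,\infty)$ with the following properties.

(a) If $p\leq4$, the AT criterion is exact whenever $\beta\leq\beta_0$ or $\alpha\geq\alpha_0$.

(b) If $p\geq5$, there is a nonempty open interval $I\subset(0,\infty)$ such that, whenever $\beta\leq\beta_0$ and $\alpha\beta^2\in I$, the map $T$ has a stable fixed point but (\ref{RS}) fails.
\end{theorem}
Both proofs use the next result, which also contains the region (\ref{old}).

\begin{theorem}\label{Th3}
For all $p,\alpha,\beta$, if (\ref{RS}) holds then the infimum is attained at a stable fixed point. If
\begin{equation}
(1-e^{-\beta})^2(p-1)p\alpha<2^{p-1},
\label{new}
\end{equation}
then every fixed point $\zeta$ is stable and (\ref{RS}) holds with the limit $\PP(\zeta)$.
\end{theorem}
We expect that the rectangle in Theorem \ref{Th1} can be removed, but we have not been able to prove this. For $p=4$ some restriction should be needed, since the transition at zero temperature is predicted to be discontinuous \cite{MRS}.

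Let us compare with earlier work. The replica symmetric solution is known under Gibbs uniqueness and related conditions \cite{MS,A2,BCS,CC}. For large $K$, it was obtained conditionally in \cite{CMR}, and He, Li and Yang \cite{HLY} proved it for hard constraints up to the condensation threshold. The M\'ezard--Parisi formula \cite{PMP} (see also \cite{OAI}) now gives $\lim F_N$ for all parameters as an infimum over hierarchies of measures, but it does not say when this reduces to (\ref{RS}). In the Sherrington--Kirkpatrick model, the AT condition was shown to be necessary by Toninelli \cite{Ton}, and sufficient by Chen \cite{Chen} for a centered Gaussian field and by Lopatto \cite{Lop} for a constant field. It can be insufficient in mixed models \cite{MSch}. In diluted models with a spin-flip symmetry the relevant fixed point is $\delta_0$ and the criterion becomes the Kesten--Stigum bound; see \cite{GT,Gu} for cases where it is exact. The $K$-sat model has no such symmetry, and its fixed points are not explicit.

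Several ideas below are borrowed. Section \ref{SecNec} is a diluted version of Toninelli's perturbation. Section \ref{SecSuf} combines planting \cite{ACO,CKPZ} with conditioning on neighborhood types \cite{BC,DSS}. Subadditivity of a quadratic measure of information on trees comes from \cite{EKPS,BCMR}, and Gaussian approximation of the reconstruction problem from \cite{Sly,MSS}. The large connectivity limit of $K$-sat was studied in \cite{Plarge}. Our main tool is the identity in Lemma \ref{LemId}, in which the nonlinear effect at a variable appears as a function that is both nonnegative and positive definite.

In Section \ref{SecTree} we will collect basic properties of $L$ and describe the limiting tree. In Section \ref{SecNec} we will show that stability is necessary, and in Section \ref{SecSuf} that stability together with non-reconstruction is sufficient. The identity is derived in Section \ref{SecId}, and the last two sections use it to prove Theorems \ref{Th1} and \ref{Th2}.

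\section{The stability parameter and the tree}\label{SecTree}

Given a fixed point $\zeta$, let $\nu$ be the law of $h$ and $\eta$ the law of the message $u$. Both are symmetric, and $\nu$ is compound Poisson with Fourier transform
$$
\hat\nu(k)=e^{-\psi(k)},\qquad\psi(k)=d\,\e(1-\cos ku).
$$
We will often use the Palm formula: when one or two clauses are selected from a Poisson family, the remaining ones form an independent copy of that family. In the notation (\ref{u}),
\begin{equation}
|\varphi'|=\frac{\kappa P(1-y_1)}{1-\kappa P}\leq\kappa P,\qquad\bigl|(\log|\varphi'|)'\bigr|\leq2.
\label{der}
\end{equation}

\begin{lemma}\label{LemRho}
There is a symmetric probability measure $\rho$ on $\supp\eta$ with $\int Lf\,d\rho=\lambda\int f\,d\rho$ for all $f$. Moreover, $\|L^r1\|_\infty\leq C\lambda^r$ with $C$ independent of $r$.
\end{lemma}
\textbf{Proof.} Since $\supp\eta+\supp\nu\subseteq\supp\nu$, the adjoint of $L$ preserves the measures on $\supp\eta$. Its values are symmetric because of the sign $J_p$. Schauder's theorem, applied to the normalized adjoint, gives an eigenmeasure $\rho$ with some eigenvalue $\lambda'>0$. By (\ref{der}), each map $x\mapsto\varphi(x+h)$ is a $\kappa$-contraction, and the derivative of any composition of such maps varies over $[-b,b]$ by a factor of at most $\exp(4b/(1-\kappa))$. Therefore $\sup L^r1\leq C\inf L^r1$. Since $\int L^r1\,d\rho=(\lambda')^r$, both claims follow.
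\qed

In particular, $\inf L1\leq\lambda\leq\sup L1$.

\begin{lemma}\label{LemBound}
If a stable fixed point exists then $\alpha\kappa^2\leq C$, where $C$ depends only on $p$.
\end{lemma}
\textbf{Proof.} Suppose first that $\beta\leq1$, so that $b\leq\kappa$. By (\ref{der}), $\e\varphi'(x)^2\geq c\kappa^2\sech^4x$. Using $\sech x\geq e^{-x^2/2}$ and $\hat\nu(k)\geq e^{-db^2k^2/2}$, we get
$$
\lambda\geq c\alpha\kappa^2\,\e e^{-2h^2}\geq c\alpha\kappa^2(1+4db^2)^{-1/2},
$$
which gives the claim.

Now let $\beta\geq1$ and let $d$ be large. Suppose that $\p(|h|\geq x)\geq1/2$ for some $x\in[0,b]$. With probability at least $4^{1-p}$, all inputs of a clause satisfy $J_jz_j\geq\tanh x$. In this case $1-\kappa P\leq pe^{-2x}$ and $P\geq2^{1-p}$, so $|u|\geq c(1+x)$. The Erd\H{o}s--Littlewood--Offord inequality then gives $\p(|h|<x+1)\leq Cd^{-1/2}\leq1/2$. Starting from $x=0$, we conclude that $\p(|h|\geq b)\geq1/2$.

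If $0\leq J_1x\leq b$ and $J_jz_j\geq\tanh b$ for the other inputs, then $1-\kappa P\leq2p(1-y_1)$ and so $|\varphi'(x)|\geq c$. Hence $L1(x)\geq cd\,\p(|x+h|\leq b)$. For a sum $X=\sum_{i\leq m}\xi_ia_i$ with random signs and $0\leq a_i\leq b$, Khinchin's inequality gives
$$
\frac{\sum a_i}{\sqrt{3m}}\leq\e|X|=\sum a_i\,\e\,\xi_i\,{\rm sgn}X
\leq\sum a_i\,\p(|X-\xi_ia_i|\leq a_i)\leq2\,\p(|X|\leq b)\sum a_i.
$$
Applying this to $\pm x+h$, we get $\p(|x+h|\leq b)\geq(12(d+1))^{-1/2}$ for $|x|\leq b$. Thus $\lambda\geq c\sqrt d>1$.
\qed

Consider the Galton--Watson tree with root variable $o$, in which each variable has a Poisson$(d)$ number of child clauses and each clause has independent signs and $p-1$ child variables. Since $T(\zeta)=\zeta$, we can attach fields $h_x$ to the variables so that each $h_x$ is the sum of the messages of its child clauses, and the fields in generation $r$ are i.i.d. with law $\nu$ given the first $r$ generations. The Gibbs measures on the first $r$ generations, with these fields acting on generation $r$, are consistent. They define a Gibbs average $\langle\,\cdot\,\rangle$ on the whole tree. Let
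\begin{equation}
z=\langle\sigma_o\rangle=\tanh h_o,\qquad
\tilde z=\lim_{r\to\infty}\bigl\langle\sigma_o\,\big|\,\text{spins in generation }r\bigr\rangle.
\label{ztilde}
\end{equation}
The limit exists by the Markov property and reverse martingale convergence. We say that \emph{non-reconstruction} holds if $\tilde z=z$ almost surely.

\section{Stability is necessary}\label{SecNec}

We will use the one-step bound of Franz and Leone \cite{FL,PT}, which holds for all $p\geq2$ in the $K$-sat model (see \cite[Theorem 6.5.1]{SG2} and \cite[Section 2]{PMP}). Let $(z,\tilde z)$ be any pair in $[-1,1]^2$ with $\e(\tilde z|z)=z$, and let $\zeta$ be the law of $z$. Give each input an independent copy of this pair. Write $\tilde Z$ and $\tilde\theta$ for $Z$ and $\theta$ evaluated at the inputs $\tilde z$, and $\e_0$ for the expectation over these inputs given everything else. Then, for $0<m\leq1$,
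\begin{equation}
\limsup_{N\to\infty}F_N\leq\log2+\frac1m\e\log\e_0\tilde Z^m-\frac{(p-1)\alpha}{m}\e\log\e_0e^{m\tilde\theta}.
\label{FL}
\end{equation}
By multilinearity, the right hand side equals $\PP(\zeta)$ at $m=1$. Therefore, if $\lim F_N=\PP(\zeta)$, its derivative at $m=1$ is not positive:
\begin{equation}
\Sigma:=\e\Ent(\tilde Z)-(p-1)\alpha\,\e\Ent(e^{\tilde\theta})\leq0,
\quad\text{where }\Ent(X)=\e_0\frac{X}{\e_0X}\log\frac{X}{\e_0X}.
\label{Sigma}
\end{equation}

\begin{lemma}\label{LemNec}
If (\ref{RS}) holds then the infimum is attained at a stable fixed point.
\end{lemma}
\textbf{Proof.} The functional $\PP$ is continuous and unchanged by symmetrization, so it has a symmetric minimizer $\zeta$. Let $M_r(\zeta)=\int((1+z)/2)^r\,d\zeta>0$. By the Palm formula and the power series of $\theta$, the derivative of $\PP$ at $\zeta$ in the direction $T(\zeta)-\zeta$ equals
$$
-D\sum_{r\geq1}\frac{\kappa^r}{r}\bigl(M_r(T(\zeta))-M_r(\zeta)\bigr)^2M_r(\zeta)^{p-2}.
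$$
It must be nonnegative, so $T(\zeta)=\zeta$.

We apply (\ref{Sigma}) to $\tilde z=z+\epsilon f(h)(1-z^2)\xi$, where $z=\tanh h$, the function $f$ is bounded and $\xi$ is a random sign. Let $X$ be $\tilde Z$ or $e^{\tilde\theta}$. Let $\langle\,\cdot\,\rangle$ be the Gibbs average on the corresponding star or single clause, with the fields $h_i$ acting on the input spins. Then
$$
\frac{X}{\e_0X}=\Bigl\langle\prod_i\bigl(1+\epsilon f(h_i)\xi_i(\sigma_i-z_i)\bigr)\Bigr\rangle
=1+\epsilon\sum_ia_i\xi_i+\epsilon^2\sum_{i<j}a_{ij}\xi_i\xi_j+\cdots,
$$
where $a_{ij}-a_ia_j=f(h_i)f(h_j)\,{\rm Cov}(\sigma_i,\sigma_j)$. Expanding $x\log x$ around $1$,
$$
\Ent(X)=\sum_i\Bigl(\frac{\epsilon^2a_i^2}{2}+\frac{\epsilon^4a_i^4}{12}\Bigr)+\frac{\epsilon^4}{2}\sum_{i<j}(a_{ij}-a_ia_j)^2+O(C^{n+1}\epsilon^5).
$$
By the Palm formula and $T(\zeta)=\zeta$, a clause of the star looks like a single clause with $p$ independent fields of law $\nu$. The terms with one index therefore cancel in $\Sigma$. Pairs inside one clause get the coefficient $d\binom{p-1}{2}-(p-1)\alpha\binom p2=-D/2$, and pairs in different clauses get $D^2/2$. Computing the covariances as mixed derivatives in the two fields and letting $\epsilon\to0$, we obtain
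\begin{align*}
&D^2\iint\e\,\varphi_1'(x)^2\varphi_2'(x')^2\sech^4\bigl(\varphi_1(x)+\varphi_2(x')+h\bigr)\,dA(x)dA(x')\\
&\qquad\leq D\iint\e\,\varphi'(x)^2\sech^4\bigl(\varphi(x)+x'\bigr)\,dA(x)dA(x')
\end{align*}
for $A=f^2\nu$, where $\varphi_1,\varphi_2$ are independent copies of $\varphi$. Both kernels are bounded and continuous, so the inequality extends to all finite measures $A$ on $\supp\nu$. For $A=\rho*\nu$, Lemma \ref{LemRho} turns it into $\lambda^2\int\sech^4d(\rho*\rho*\nu)\leq\lambda\int\sech^4d(\rho*\rho*\nu)$. Hence $\lambda\leq1$.
\qed

\section{From the tree to the free energy}\label{SecSuf}

In this section we reduce the converse to a question about the tree.

\begin{theorem}\label{ThSuf}
If $\zeta$ is a stable fixed point and non-reconstruction holds, then (\ref{RS}) holds with the limit $\PP(\zeta)$.
\end{theorem}
\textbf{Proof.} By (\ref{FL}), it is enough to show that $\liminf F_N\geq\PP(\zeta)$. Constants $C$ will depend only on $p,\alpha,\beta$.

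\medskip\noindent
\emph{Step 1.} Let $\bar h_x=\artanh\langle\sigma_x\rangle$ be the total fields on the tree. Give the variables i.i.d. labels from a finite set. A \emph{local rule} assigns to each variable $x$ a number bounded in absolute value by $b\deg x$, as a function of its labelled neighborhood of a fixed depth $R\geq 1$. We claim that, along some sequence of local rules, the joint law of any ball around $o$ and the numbers in it converges to the joint law of this ball and $(\bar h_x)$.

Mark each variable with probability $\epsilon$ and give it an independent field $\omega_x$ with law $\nu$. Start by letting each variable send $\omega_x$ to its clauses, and then iterate. Clauses send the messages (\ref{u}), an unmarked variable sends to a clause the sum of the messages from its other clauses, and a marked variable keeps sending $\omega_x$. Every field sent towards the root has law $\nu$.

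After at least $R$ iterations, such a field is a function of the next $R$ generations and of i.i.d. inputs in the last of them. We bound its variance over these inputs by the Efron--Stein inequality. Changing one input moves one message within $[-b,b]$, and the change propagates only along an unmarked path. Since $(f(u)-f(u'))^2\leq2b\int_{-b}^bf'^2$, the expected variance is at most
$$
4b^2D(1-\epsilon)^R\|L^{R-1}1\|_\infty\leq C(1-\epsilon)^R,
$$
by Lemma \ref{LemRho}. So the iteration converges in $L^2$. In the limit, the fields entering a ball are i.i.d. with law $\nu$, and the ball has no marks with probability tending to one as $\epsilon\to0$. To get the claim, we take $\epsilon$ small, then $R$ large, then round $\omega_x$ to finitely many values, and assign to $x$ the sum of its incoming messages.

\medskip\noindent
\emph{Step 2.} Fix a local rule. Apply it in the random formula, to the tree of non-backtracking paths from each variable $i$, and call the result $\bar h_i$. Let $\mu_i$ be the law of a spin with mean $\tanh\bar h_i$. By the mean parametrization of exponential families, each clause $a$ has unique numbers $g_{a,i}$, one for each of its $p$ edges, such that the probability measure
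$$
\mu_a=w_a\prod_{i\in a}\mu_i,\qquad w_a(\sigma)=\frac{1}{Z_a}\exp\Bigl(\theta_a(\sigma)-\sum_{i\in a}g_{a,i}\sigma_i\Bigr),
$$
has marginals $\mu_i$. They depend continuously on $(\bar h_i)_{i\in a}$. Each $g_{a,i}$ is a message of the form (\ref{u}), so $|g_{a,i}|\leq b$ and $|\log w_a|\leq C$. Substituting for $\theta_a$, we get $NF_N\geq\e\log W+\e\sum_iB_i$, where
$$
W=\sum_\sigma\prod_i\mu_i(\sigma_i)\prod_aw_a(\sigma),\qquad
B_i=\log2\cosh\bar h_i-\Bigl|\bar h_i-\sum_{a\ni i}g_{a,i}\Bigr|+\frac1p\sum_{a\ni i}\log Z_a.
$$
If the ball of depth $r$ around $i$ is a tree, then $\prod\mu_j\prod w_a$ is a probability measure on its spins. Let $\Delta_r(i)$ be the mean absolute change in the mean of $\sigma_i$ under this measure when the spins at depth $r$ are revealed. If the ball is not a tree, let $\Delta_r(i)=2$. Deleting clauses cannot increase $\Delta_r(i)$, because the measure of a subtree is a marginal. We will show that, for every $r$,
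\begin{equation}
\liminf_{N\to\infty}F_N\geq\e B_o-C\bigl(\e\deg(o)\Delta_r(o)\bigr)^{1/2},
\label{lower}
\end{equation}
where the right hand side is computed on the tree.

This is enough. By Step 1, we can pass in (\ref{lower}) to the true total fields. The last term then vanishes as $r\to\infty$, by non-reconstruction. The $g_{a,i}$ become the true messages, so the middle term of $B_o$ is zero, and by the Palm formula
$$
\e B_o=\e\log2\cosh h+\alpha\,\e\theta-d\,\e\log\frac{\cosh(h+u)}{\cosh h}.
$$
This equals $\PP(\zeta)$, because $\e\log Z=\e\log\cosh h-d\,\e|u|$ and $\e\theta=\e\log\frac{\cosh(h+u)}{\cosh h}-\e|u|$.

\medskip\noindent
\emph{Step 3.} Cut each edge $e$ into a \emph{half-edge} at its variable and a \emph{slot} at its clause. Let $t_e^0$ be the label of the variable. Let $s_e^l$ consist of the position of $e$ in its clause, the signs of the clause and the values $t^l$ on its other edges. Let $t_e^{l+1}$ consist of the label of the variable and the multiset of the values $s^l$ on its other edges. The \emph{type} of $e$ is $(t_e^R,s_e^R)$. A type $t$ determines the degree of the variable and its measure $\mu_i=:\mu_t$.

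By induction on $l\leq R$, any rematching of slots with half-edges of the same type preserves all types. We condition on $M$, the signs, the labels and the class of the formula under such rematchings. The conditional law $\p$ is that of a uniform type-preserving matching, and all $\mu_i$ and $w_a$ are now fixed.

Given $\epsilon>0$, choose a finite set $\TT$ of types that have positive probability on the tree and total probability at least $1-\epsilon$. By the law of large numbers for neighborhood counts, the following holds with probability $1-o(1)$, for some $\epsilon'>0$. We have $M\leq2\alpha N$, and there is a list $a_1,\ldots,a_m$ of all but $C\epsilon N$ clauses, determined by the class, which uses only types in $\TT$ and leaves at least $\epsilon'N$ slots of each of these types unused. We keep only these clauses, which changes $\log W$ by at most $C\epsilon N$. Let $G_k$ be the matching of the slots of $a_1,\ldots,a_k$.

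Define the planted law $\p^*$ as follows. Draw $\sigma$ from $\prod\mu_i$. For each $k$, draw spins for the slots of $a_k$ independently from $\mu_{a_k}$. Match each slot to a uniform free half-edge with the same type and spin, ignoring the spin if there is none. By Hoeffding's inequality, outside an event of probability $\exp(-N^{1/4})$, the proportion of free half-edges of type $t\in\TT$ with spin $s$ is $\mu_t(s)+O(N^{-1/3})$ at all times. While this holds, the likelihood ratio of $\p^*$ to $\p$ for the tuple ${\bf e}$ of half-edges chosen at step $k$, given $\sigma$ and $G_{k-1}$, is
\begin{equation}
w_{a_k}(\sigma_{\bf e})+o(1).
\label{LR}
\end{equation}
It is always at most polynomial in $N$.

\medskip\noindent
\emph{Step 4.} Let ${\cal K}$ be the relative entropy of the law of $G_m$ under $\p^*$ with respect to its law under $\p$. The function $x\log x$ vanishes at $1$ and is Lipschitz on the range of $w_a$, so the chain rule and (\ref{LR}) give
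\begin{equation}
{\cal K}\leq C\sum_{k\leq m}\e^*\Av_{\bf e}\bigl|\e^*\bigl(w_{a_k}(\sigma_{\bf e})\,\big|\,G_{k-1}\bigr)-1\bigr|+o(N),
\label{KL}
\end{equation}
where ${\bf e}$ is uniform over the free tuples of the required types. Consider the $p$ balls of depth $r$ around ${\bf e}$ in $G_{k-1}$. Their size is bounded. We need two facts, both uniform in $k$.

First, up to $o(1)$ in total variation, these balls are disjoint trees, they have the same law under $\p^*$ and $\p$ as trees with types, and their spins under $\p^*$ have the law $\prod\mu_i\prod w_a$. To see this, note that given all drawn spins the matching is uniform within each type and spin, and explore the balls one edge at a time. By the law of large numbers, up to $o(1)$, the chance that a half-edge is matched and the types of the clause it leads to do not depend on its spin, since all slots of type $t$ have the marginal $\mu_t$. The other spins of that clause follow $\mu_a$ conditioned on the known one. Likewise, the types at a variable reached from a slot do not depend on the spin.

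Second, if $n_{t,s}$ and $f_{t,s}>0$ count all and free half-edges of type $t\in\TT$ and spin $s$, then
$$
\p^*(\sigma,G_{k-1})=\prod_i\mu_i(\sigma_i)\prod_{l<k}\mu_{a_l}(\sigma)\prod_{t,s}\frac{f_{t,s}!}{n_{t,s}!}.
$$
Suppose that we change a bounded number of spins, so that $n_{t,s}-f_{t,s}$ changes by $j_{t,s}$. On the above event, the last product is multiplied by $(1+o(1))\prod\mu_t(s)^{-j_{t,s}}$. So the conditional law of the spins in the interior of the balls, given $G_{k-1}$ and all other spins, is within $o(1)$ of the one defined by $\prod\mu_i\prod w_a$.

By Jensen's inequality, we may condition on these other spins in (\ref{KL}). Since $w_a$ has mean one under $\prod\mu_i$, the two facts bound the $k$th term by $C\,\e\sum_{i\in{\bf e}}\Delta_r(i)+o(1)$, computed in $G_{k-1}$ under $\p$. Under $\p$, we can take ${\bf e}$ to be the tuple actually matched to $a_k$, and restoring all other clauses only increases $\Delta_r$. Hence
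$$
{\cal K}\leq C\,\e\sum_i\deg(i)\Delta_r(i)+o(N).
$$

\noindent
\emph{Step 5.} By (\ref{LR}), $\p^*(W\leq e^{-\epsilon N})\leq e^{o(N)}\e(W;W\leq e^{-\epsilon N})+o(1)\to0$. The entropy inequality then gives $\p(W>e^{-\epsilon N})\geq e^{-2({\cal K}+1)}$. A switching changes $\log W$ by at most $C$, so by Azuma's inequality
$$
\e\log W\geq-\epsilon N-C\sqrt{N({\cal K}+1)}.
$$
We average over the classes, using $|\log W|\leq CM$ on the exceptional ones. Local convergence of the formula to the tree, followed by $\epsilon\to0$, gives (\ref{lower}).
\qed

\section{A Fourier identity}\label{SecId}

From now on $(z,\tilde z)=(\tanh h,\tanh\tilde h)$ is the pair (\ref{ztilde}), and $\delta=\e(\tilde z-z)^2$. Our goal is to show that $\lambda\leq1$ forces $\delta=0$. A tilde on $y_j,P,u$ means that the inputs $z_j$ are replaced by $\tilde z_j$. We identify measures on $\Reals$ with measures on the diagonal of $\Reals^2$, and write
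$$
k=s+t,\qquad S(t)=\sech(\pi t/2),\qquad\text{so that}\quad\sech x=\frac12\int e^{itx}S(t)\,dt.
$$
Let $\mu$ be the law of $(h,\tilde h)$ weighted by $\cosh h/\cosh\tilde h$. By Bayes' formula at depth $r$ and passage to the limit, the law of $(h,\tilde h)$ is that of $(\sum u_l,\sum\tilde u_l)$, computed from independent copies of $(z,\tilde z)$ and weighted by $\tilde Z/Z$. Since $Z=e^{-\sum|u_l|}\cosh\sum u_l$, the weight in $\mu$ is a product over the clauses, and
\begin{equation}
\hat\mu(s,t)=\hat\nu(k)e^{-Y(s,t)},\qquad
Y(s,t)=d\,\e\bigl(\cos ku-e^{|u|-|\tilde u|}\cos(su+t\tilde u)\bigr).
\label{Y}
\end{equation}
For $0\leq x\leq1$, the function $\hat\nu e^{-xY}$ is a positive multiple of the exponential of a positive definite function. It is therefore positive definite, and it takes values in $(0,1]$.

Let $\xi=\kappa(P-\tilde P)/(1-\kappa P)$. The second term in the definition of $Y$ is the real part of $e^{-ik|u|}(1+\xi)^{(1+it)/2}$. Since $\e_0\xi=0$, Taylor's formula gives $Y=(1+t^2)\hat\Gamma$, where
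\begin{equation}
\hat\Gamma(s,t)=\frac d4\,\e\int_0^1\frac{(1-x)\xi^2}{(1+x\xi)^{3/2}}\cos\Bigl(k|u|-\frac t2\log(1+x\xi)\Bigr)dx.
\label{Gamma}
\end{equation}
This is the Fourier transform of a finite, positive, even measure $\Gamma$ on $\Reals^2$, which is nonzero if $\delta>0$. Finally, let $Y_j$ be defined like $Y$ with only the $j$th input replaced by $\tilde z_j$, and let $Y_{\rm lin}=\sum_{j<p}Y_j$.

\begin{lemma}\label{LemId}
There is a number $\delta'$ with $e^{-4b}\delta\leq\delta'\leq e^{4b}\delta$ such that
\begin{equation}
(1-\lambda)\delta'=\frac14\iint\hat\rho(k)S(s)S(t)\Bigl(\hat\nu(k)(Y-Y_{\rm lin})-(1+t^2)^2\,m(s,t)\Bigr)ds\,dt,
\label{Id}
\end{equation}
where the function
$$
m=\hat\Gamma^2\int_0^1(1-x)\hat\nu e^{-xY}dx
$$
is nonnegative and positive definite.
\end{lemma}
\textbf{Proof.} Add a field $g\in[-b,b]$ at the root. Let $V(g)$ be the expected variance of the conditional mean of $\sigma_o$ given the spins at infinity. With $a=\tanh g$, the law of these spins is reweighted by $(1+a\tilde z)/(1+az)$, so
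$$
V(g)=\e\frac{(1-a^2)^2(\tilde z-z)^2}{(1+a\tilde z)(1+az)^3}
$$
lies between $e^{-4b}\delta$ and $e^{4b}\delta$. Writing $V$ as the variance minus the conditional variance,
$$
V(g)=\int\sech(x+g)\sech(X+g)\,d(\nu-\mu)(x,X)=\frac14\iint\cos(kg)S(s)S(t)\hat\nu\,(1-e^{-Y}).
$$
If we replace $1-e^{-Y}$ by $Y_j/d$, we get the same variance for the tree with one extra clause at the root, in which we observe only the subtree of the $j$th variable $x_j$ of this clause. Let $\varphi(g+h)$ be the message from the clause to $x_j$. The conditional mean of $\sigma_o$ given $\sigma_{x_j}$ is affine with slope $\varphi'(g+h)$, so this variance equals $\e\varphi'(g+h)^2V(\varphi(g+h))$. Summing over $j$,
$$
LV(g)=\frac14\iint\cos(kg)S(s)S(t)\hat\nu\,Y_{\rm lin}.
$$
Subtract the two formulas, integrate against $\rho$ and set $\delta'=\int V\,d\rho$. It remains to note that $\hat\nu(e^{-Y}-1+Y)=(1+t^2)^2m$.
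\qed

\noindent
\textbf{Proof of Theorem \ref{Th3}.} The first claim is Lemma \ref{LemNec}. Assume (\ref{new}). By (\ref{der}), $\lambda\leq D\kappa^22^{1-p}<1$. By (\ref{Y}),
$$
\chi:=1-\e\sqrt{\frac{1-\tilde z^2}{1-z^2}}=1-e^{-Y(0,0)}\leq d\,\e\Bigl(1-\sqrt{\frac{1-\kappa\tilde P}{1-\kappa P}}\,\Bigr).
$$
Replace $y_j$ by $\tilde y_j$ one at a time, and let $w$ be the current product of the other factors. The $j$th increment is the gap in Jensen's inequality for $f_1(\tilde y_j)$, while $\chi$ is the expected gap for $f_2(\tilde y_j)$, where
$$
f_1(x)=\sqrt{\frac{1-\kappa wx}{1-\kappa P}},\qquad f_2(x)=\sqrt{\frac{x(1-x)}{y_j(1-y_j)}}.
$$
Since $1-\kappa wx\geq1-x$ and $1-\kappa P\geq1-y_j$, we have $|f_1''(x)|\leq\kappa^2wx|f_2''(x)|$. Averaging the Taylor remainder over $J_j$ replaces the factor $x$ by $1/2$, and $\e w=2^{2-p}$. Thus $\chi\leq D\kappa^22^{1-p}\chi$, so $\chi=0$ and $\tilde z=z$. Now Theorem \ref{ThSuf} applies.
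\qed

When $p=2$ we have $Y=Y_{\rm lin}$. So, if $\lambda\leq1$ and $\delta>0$, we get a contradiction with (\ref{Id}) as soon as we show that
\begin{equation}
\iint\Phi\,m>0,\qquad\text{where }\Phi(s,t)=\hat\rho(k)S(s)S(t)(1+t^2)^2.
\label{goal}
\end{equation}
The only obstacle is that $\hat\rho$ changes sign. We will use a classical device of Wiener. The function $\Lambda(s,t)=(1-|s|)_+(1-|t|/4)_+$ has a nonnegative Fourier transform. Hence, for every real continuous positive definite function $f$ and every $a\in\Reals^2$,
\begin{equation}
\iint\Lambda(\,\cdot-a)f\leq\iint\Lambda f.
\label{Wiener}
\end{equation}

\begin{lemma}\label{LemHalf}
If $p=2$ and $\beta\leq1/2$, then non-reconstruction holds at every stable fixed point.
\end{lemma}
\textbf{Proof.} Since $\rho$ lives on $[-1/4,1/4]$, we have $\hat\rho(k)\geq1-|k|/2\pi$ for $|k|\leq2\pi$, and $\hat\rho(k)\geq-(|k|-2\pi)_+/4$ for all $k$. On the support of $\Lambda$,
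$$
\hat\rho(k)\geq(1-|s|/6)(1-|t|/4),\qquad S(s)\geq1-\pi|s|/4,\qquad S(t)(1+t^2)^2\geq1.
$$
For the first bound, compare with $1-(|s|+|t|)/2\pi$ at the four corners. For the last one, the power series shows that $(\cosh(\pi t/2)-(1+t^2)^2)/t^4$ increases in $t>0$, and $\cosh2\pi<289$. Together these bounds give $\Phi\geq\Lambda$ on this support.

Next, $x_+\leq\frac{4}{e\pi}e^{\pi x/4}$ and $S(t)\leq2e^{-\pi|t|/2}$ give
$$
\Phi\geq-0.0034\,e^{-\pi|s|/4}f(t),\qquad f(t)=(1+t^2)^2e^{-\pi|t|/4}.
$$
By convexity, $e^{-\pi|s|/4}\leq\sum_ie^{-\pi|i|/4}(1-|s-i|)_+$, and these coefficients add up to $\coth(\pi/8)<2.7$. Also $f(t)\leq\sum_jf_j(1-|t-4j|/4)_+$, where $f_j$ is the maximum of $f$ on $[4j-4,4j+4]$. We have $f\leq14$ and $f(8)<8$, and for $t\geq8$ the function $f$ decreases and $f(t+4)\leq f(t)/4$. So $\sum f_j\leq70+64/3<92$.

We have shown that $\Phi$ is at least $\Lambda$ minus a positive combination of translates of $\Lambda$ with total weight $0.0034\cdot2.7\cdot92<0.85$. By (\ref{Wiener}), $\iint\Phi m\geq0.15\iint\Lambda m$, which is positive if $\delta>0$.
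\qed

\section{Proof of Theorem \ref{Th1}}

Let $p=2$. By Lemma \ref{LemBound}, there is $\alpha_0$ such that no fixed point is stable when $\alpha\geq\alpha_0$ and $\beta\geq1/2$. Theorems \ref{Th3} and \ref{ThSuf} and Lemma \ref{LemHalf} therefore cover the cases $\alpha\leq1$, $\alpha\geq\alpha_0$ and $\beta\leq1/2$.

It remains to consider an arbitrary sequence of fixed points with $b\to\infty$ and $1\leq\alpha\leq\alpha_0$. Let $\epsilon=\alpha-1$. We will show that if they are stable then $\epsilon b$ is bounded and, eventually, non-reconstruction holds. We will also show that if $\epsilon b\to0$ then they are eventually stable. By Theorems \ref{Th3} and \ref{ThSuf}, this will finish the proof. We pass to subsequences freely.

For $p=2$ we have $\varphi(x)=\pm\phi(\pm x)$ with independent signs, where
$$
\phi(x)=-\tfrac12\log\bigl(1-\kappa y(x)\bigr)=\ell(x)-\ell(x-b),\quad y(x)=\frac{1+\tanh x}{2},\quad\ell(x)=\tfrac12\log(1+e^{2x}).
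$$
For even finite signed measures on $\Reals^2$, define a scalar product and an operator $\CC$ by
\begin{align*}
(A,B)&=\int\sech x\,\sech^3X\,d(A*B)(x,X)=\frac18\iint S(s)S(t)(1+t^2)\hat A\hat B,\\
\int f\,d(\CC A)&=\int\sum_\pm f\bigl(\pm(\phi(x),\phi(X))\bigr)\,\phi'(x)^{1/2}\phi'(X)^{3/2}\,dA(x,X).
\end{align*}
On the diagonal, the adjoint of $L$ is $A\mapsto\alpha\,\CC(\nu*A)$. Let $\bar\mu$ be the positive measure with Fourier transform $\int_0^1\hat\nu e^{-xY}dx$.

\begin{lemma}\label{LemC}
We have $\|\CC A\|\leq\|A\|$ and $\Gamma=\alpha\,\CC(\bar\mu*\Gamma)$. If $A$ lives on the diagonal, then
\begin{equation}
\alpha(\CC A,\nu*\CC A)\leq\lambda(\CC A,A).
\label{Ray}
\end{equation}
\end{lemma}
\textbf{Proof.} The kernel
$$
\sqrt{\phi'(x)}\,\sech(x'-\phi(x))=\frac{\sqrt\kappa\,\sech x\,\sech x'}{2(1-\kappa y(x)y(x'))}
$$
is symmetric and positive semidefinite, and therefore so is the form $(\CC A,B)$. If an operator $U$ is symmetric for a semidefinite form, the sequence $\|U^rA\|$ is log-convex, so a bound $\|U^rA\|\leq C_Aa^r$ implies $\|UA\|\leq a\|A\|$. Since $\phi'(X)+\phi'(-X)\leq1$, the operator $\CC$ does not increase total variation, and this gives the first claim. For (\ref{Ray}), use $UA=\alpha\,\nu*\CC A$, the form $(\CC A,B)$ and Lemma \ref{LemRho}.

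By (\ref{Y}), $\nu-\mu=(1-\partial_X^2)(\bar\mu*\Gamma)$, and all these measures have all exponential moments. Since $\phi'^{-1/2}e^{-\phi}$ is a multiple of $\cosh$, the definition of $Y$ reads
$$
Y=2\alpha\int\phi'(x)^{1/2}\phi'(X)^{-1/2}\cos\bigl(s\phi(x)+t\phi(X)\bigr)\,d(\nu-\mu).
$$
For the same reason, $(1-\partial^2)(\phi'^{-1/2}f(\phi))=\phi'^{3/2}(f-f'')(\phi)$ for smooth $f$. Moving $1-\partial_X^2$ onto the integrand and dividing by $1+t^2$ gives the equation for $\Gamma$.
\qed

\noindent
\emph{Step 1. Estimates on the fixed point.} Let
$$
v=\e h^2=2\alpha\,\e\phi(h)^2,\qquad\Pi=\e\,\ell(h-b),\qquad\Omega=1+\epsilon b.
$$
By symmetry, $\ell(h)$ equals $|h|+a$ or $a$ with equal probabilities, where $a=\ell(-|h|)\leq e^{-2|h|}/2$. Since $\psi(k)=2\alpha\,\e(1-\cos k\phi(h))$, this gives
\begin{equation}
\psi-\alpha(1-e^{-\psi})=\alpha E(k)+O(|k|\Pi),
\label{E1}
\end{equation}
where $E(k)=\e\bigl(\cos kh-\cos k(|h|+a)+1-\cos ka\bigr)$. Clearly, $|E(k)|\leq Ck^2$. Also $E(k)\geq ck^2$ for small $k$. Indeed, $\p(h=0)\geq e^{-2\alpha_0}$, and the integrand is nonnegative unless $|k|(|h|+a)>\pi$, in which case it is exponentially small in $1/|k|$.

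Next, $\phi(h)^2\leq\ell(h)^2-\ell(h)\ell(h-b)$, while $2\e\ell(h)^2\leq v+C$ and $2\e\ell(h)\ell(h-b)\geq b(\Pi-e^{-b})$. This gives the first of the inequalities
\begin{equation}
b\Pi\leq\epsilon v+C,\qquad(v/b)^2\leq C(1+b\Pi).
\label{E2}
\end{equation}
For the second, note that $0.45k^2v\leq\psi(k)\leq0.5k^2v$ for $|k|\leq1/b$. Divide (\ref{E1}) by $\psi$ and subtract its values at $k=1/b$ and $k=1/(2b)$. The left hand sides differ by at least $cv/b^2$, and the right hand sides are $O((1+b\Pi)/v)$.

From (\ref{E2}) we get $v\leq Cb\Omega$ and $b\Pi\leq C\Omega^2$. Since $\psi\leq4\alpha_0$, equation (\ref{E1}) now gives $c\psi^2\leq\epsilon\psi+Ck^2+C|k|\Omega^2/b$. Averaging the resulting bound on $\psi$ over $k\in[0,1/x]$, we obtain
\begin{equation}
\e\min(1,h^2/x^2)+\p(|u|>x)\leq C\Bigl(\frac1x+\frac{\Omega}{\sqrt{bx}}\Bigr),\qquad0<x\leq b.
\label{tail}
\end{equation}

\noindent
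\emph{Step 2. Stability implies that $\Omega$ is bounded.} Fix a small $\omega>0$; the constants will not depend on it. Let $f$ be an even function supported on $\omega b\leq|x|\leq(1-\omega)b$, with total variation ${\rm TV}(f)$. On this set, up to $O(e^{-2\omega b})$, we have $\phi(x)=x$ and $\phi'(x)=1$ for $x>0$, and $\phi'(x)=0$ for $x<0$. So (\ref{Ray}) with $A=f\,dx$ and $\lambda\leq1$ gives $\alpha(A,\nu*A)\leq(A,A)+{\rm TV}(f)^2$ for large $b$. Since $\frac34\sech^4$ is a probability density,
$$
\tfrac34(A,A)\geq\|f\|_2^2-C\,{\rm TV}(f)^2,\qquad\tfrac34(A,A-\nu*A)\leq\int f(f-\nu*f),
$$
the second bound by Plancherel's formula. Combining these inequalities,
\begin{equation}
\int f(\alpha\,\nu*f-f)\leq C\,{\rm TV}(f)^2.
\label{Dir}
\end{equation}
A fixed smooth bump dilated by $b$ gives $\epsilon b\leq C(1+v/b)$. Suppose now that $\Omega\to\infty$. Then this bound and (\ref{E2}) give $v\geq cb\Omega$ and $b\Pi\geq c\Omega^2$.

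We will test (\ref{Dir}) on a truncation of the Stein kernel
$$
\tau(x)=\alpha\,\e\bigl(\phi(h);\phi(h)>|x|\bigr).
$$
It is supported on $[-b,b]$, has integral $v$, and $\tau(x)\leq C(\Omega+\log(b/|x|))$ by (\ref{tail}). The Palm formula $\e hg(h)=d\,\e u(g(h+u)-g(h))$ says that $\nu*\tau(x)=\e(h;h>|x|)$ almost everywhere.

Let $\chi$ be the even piecewise linear function that equals one for $2\omega b\leq|x|\leq(1-2\omega)b$ and is supported on $\omega b\leq|x|\leq(1-\omega)b$. For $f=\chi\tau$, the left hand side of (\ref{Dir}) equals
\begin{equation}
\int\chi^2\tau\,(\alpha\,\nu*\tau-\tau)-\frac\alpha2\,\e\int\tau(x)\tau(x+h)\bigl(\chi(x+h)-\chi(x)\bigr)^2dx.
\label{IMS}
\end{equation}
With $\Psi(x)=\int_0^{x_+}\chi^2\tau$, the first term is $2\alpha\,\e\bigl(h\Psi(h)-\phi(h)\Psi(\phi(h))\bigr)$. The integrand vanishes for $h\leq\omega b/2$. For larger $h$ we have $\phi(h)\leq h-\ell(h-b)+e^{-\omega b}$, so the integrand is at least $-Cb^2e^{-\omega b}$. For $h\geq(1-\omega/2)b$ it equals $\Psi(b)(h-\phi(h))$. Since $2\Psi(b)\geq v/2$ for small $\omega$, the first term in (\ref{IMS}) is at least $v\Pi/2-o(1)\geq c\Omega^3$.

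In the second term, the squared difference is at most $\min(1,h^2/(\omega b)^2)$, and the integrand vanishes outside a set of measure $16\omega b$. Let $\Omega'=\Omega+\log(1/\omega)$. By the bound on $\tau$ and (\ref{tail}), this term is at most $C\Omega'^2(1+\Omega\sqrt\omega)$ in absolute value. Finally, ${\rm TV}(f)\leq C\Omega'$, since $\tau$ is monotone on each half-line. Dividing (\ref{Dir}) by $\Omega^3$, we get $c\leq C\sqrt\omega$ in the limit, which is false for small $\omega$.

\medskip\noindent
\emph{Step 3. Concentration at low frequencies.} From now on $\Omega$ is bounded, so $v\leq Cb$ and $\Pi\leq C/b$. By (\ref{E1}), $\psi^2/2\geq ck^2-C|k|/b$ for small $k$. The measure $\eta$ has atoms of mass at least $c$ at $\phi(0)$ and $\phi(\phi(0))$. These points converge to the incommensurable numbers $\frac12\log2$ and $\frac12\log3$, so $\psi$ stays away from zero on compact sets not containing $0$. Hence there is $a_0$ such that, for every $R$ and large $b$,
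\begin{equation}
\psi(k)\geq c_R|k|\quad\text{for }a_0/b\leq|k|\leq R.
\label{Cauchy}
\end{equation}
Suppose that nonzero, positive, even measures $A$ satisfy
\begin{equation}
\iint\psi(k)S(s)S(t)(1+t^2)\hat A^2\leq C\epsilon\|A\|^2.
\label{energy}
\end{equation}
By (\ref{Wiener}), the integral of $\hat A^2$ over any unit square is at most $C\|A\|^2$. Together with (\ref{Cauchy}) and $\epsilon\leq C/b$, this shows that, for every bounded weight $w\geq0$ with exponential decay,
\begin{equation}
\lim_{R\to\infty}\limsup_{b\to\infty}\frac{1}{\|A\|^2}\iint_{\{|t|>R\}\cup\{|k|>R/b\}}w\hat A^2=0.
\label{tight}
\end{equation}
The Fourier transforms of $\nu$ and $\bar\mu$ lie between $0$ and $(1-e^{-\psi})/\psi\leq1-c\psi$. So, by Lemma \ref{LemC}, (\ref{energy}) holds for $A=\Gamma$, and also for $A=\rho$ if $\lambda\geq1$.

Suppose that $\epsilon b\to0$ and $\lambda>1$. Then (\ref{tight}) gives $\|\rho\|^2\leq C/b$, and (\ref{Cauchy}) and (\ref{energy}) give
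$$
\int_{a_0}^{2a_0}\hat\rho(k/b)^2dk\leq C\epsilon b\to0.
$$
Let $\rho_\infty$ be a weak limit of $\rho$ rescaled to $[-1,1]$. Its Fourier transform is entire, equals one at zero and vanishes on an interval, which is impossible. So $\epsilon b\to0$ implies stability.

\medskip\noindent
\emph{Step 4. If $\lambda\leq1$ then $0\in\supp\rho_\infty$.} Let $x=\omega b$ with $\omega$ small. By (\ref{Cauchy}), $\e\min(1,h^2/x^2)\geq c/x$. By (\ref{tail}), the events $|h|\leq x/B$ and $|h|\geq Bx$ contribute at most $C/(Bx)$, provided $B\omega\leq1$. So, for a large constant $B$ and all small $\omega$,
\begin{equation}
\p\bigl(-B\omega b<h<-\omega b/B\bigr)\geq c/b.
\label{jump}
\end{equation}
Suppose that $a=\min\{|x|:x\in\supp\rho_\infty\}>0$. Take $\omega$ with $B\omega<a/2$ and let $\omega'=\omega/(4B)$. Let $F\geq0$ be smooth and even, equal to one on $[a/4,a-2\omega']$ and supported on $a/8\leq|x|\leq a-\omega'$. For $f=F(\cdot/b)$ we have $Lf=\alpha\,\nu*f+o(1/b)$. Since $\lambda\leq1\leq\alpha$,
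$$
\int b(\nu*f-f)\,d\rho\leq o(1).
$$
The integrand is bounded, because $v\leq Cb$. It is nonnegative outside $\supp f$, and $\rho(\supp f)\to0$. By (\ref{jump}), it is at least $c$ on the set $|x/b-a|<\omega'$, whose $\rho$-measure is bounded below. This is a contradiction.

\medskip\noindent
\emph{Step 5. Non-reconstruction.} Suppose that $\lambda\leq1$ and $\Gamma\neq0$. Comparing total masses in the equation for $\Gamma$ gives $1\leq\alpha\int_0^1e^{-x\hat\Gamma(0,0)}dx$, so $\hat\Gamma(0,0)\to0$. Therefore, uniformly on $|t|\leq R$, $|k|\leq R/b$, we have $\hat\nu e^{-xY}\to1$ and $S(s)-S(t)e^{-k^2}\to0$. By (\ref{tight}),
$$
\iint\Phi m=\frac12\int\Theta\,d\rho+o(\|\Gamma\|^2),\qquad
\Theta(g)=\iint\cos(kg)\,e^{-k^2}\bigl((1+t^2)S(t)\bigr)^2\hat\Gamma^2.
$$
The function $(1+t^2)S(t)$ is a multiple of the Fourier transform of $\sech^3$. So the last integrand is a product of positive definite functions, and $\Theta(g)\geq0$ for all $g$. Moreover, $\Theta(0)\geq c\|\Gamma\|^2$ by (\ref{Wiener}), and by (\ref{tight}) there is $\omega>0$ such that $\Theta(g)\geq\Theta(0)/2$ for $|g|\leq\omega b$. By Step 4, $\rho([-\omega b,\omega b])$ is bounded below. This proves (\ref{goal}) for large $b$, contradicting (\ref{Id}), and finishes the proof.
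\qed

\section{Proof of Theorem \ref{Th2}}

We begin with the limit $\beta\to0$. For a centered Gaussian $g$ with variance $v$, let $A_r=\e\sech^rg$ and $q=Q(v)=1-A_2$. Define
$$
\lambda_0(v)=\frac{(p-1)vA_4}{1+q},\qquad\gamma_0(v)=\frac{v}{(1+q)^{p-1}},\qquad
\varsigma(x)=v\Bigl(\Bigl(1+\frac{x}{1+q}\Bigr)^{p-1}-1\Bigr),
$$
$$
G(x)=\frac14\iint S(s)S(t)e^{-vk^2/2}\bigl(1-e^{-(1+t^2)\varsigma(x)/2}\bigr)ds\,dt.
$$
Applying $(1-\partial^2)/2$ to $\sech$, we see that the measure $\frac14S(s)S(t)e^{-vk^2/2}ds\,dt$ integrates the powers $0,1,2$ of $(1+t^2)/2$ to $A_2$, $A_4$ and $6A_6-4A_4$. In particular, $G'(0)=\lambda_0$.

By Gaussian integration by parts,
\begin{equation}
vA_2=\e g\tanh g,\qquad vQ'=v(3A_4-2A_2)=\e g\tanh g\sech^2g\in[0,q].
\label{IBP}
\end{equation}
Hence $\sqrt v/(1+q)$ increases. So does $\sqrt vA_4$, and therefore $\lambda_0$ increases from $0$ to $\infty$. Let $\lambda_0(v_*)=1$. Since $Q'<A_4$ for $v>0$, the function $\gamma_0$ is strictly increasing on $[0,v_*]$. Let $\gamma_*=\gamma_0(v_*)$.

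\begin{lemma}\label{LemG}
If $p\leq4$ and $v\leq v_*$ then $G(x)<x$ on $(0,1-q]$, and $G''(0)<0$ at $v=v_*$. If $p\geq5$ then $G''(0)>0$ at $v=v_*$.
\end{lemma}
\textbf{Proof.} Let $p\leq4$ and $a=(1-q)/(1+q)$. We may assume that $v>0$, and we claim that $(p-2)\lambda_0a<1$. This is clear unless $p=4$ and $q\leq1/3$. In that case let $r=A_4/A_2$. By (\ref{IBP}) and the Cauchy--Schwarz inequality,
$$
vA_2^2\leq q\leq vA_2,\qquad vA_2(3r-2)^2\leq1-r.
$$
So $2\lambda_0a\leq6rq/(1+q)^2$, which is less than one if $r<8/9$. If $r\geq8/9$ then $q\leq vA_2\leq1/4$, and it is at most $24/25$. This proves the claim. By Jensen's inequality, for $0\leq x\leq1$ and some $c>0$,
$$
1-\frac{G(A_2x)}{A_2}\geq\exp\Bigl(-\lambda_0\frac{(1+ax)^{p-1}-1}{(p-1)a}\Bigr)\geq\exp\Bigl(-x-\frac{x^2}{2}-\frac{x^3}{3}+cx^2\Bigr).
$$
The right hand side is positive and at least $(1-x)e^{cx^2}$, which gives both statements.

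Now let $p\geq5$ and $v=v_*$. Since $A_r\geq(1+rv)^{-1/2}$, we have $\lambda_0(5/8)>1$, so $v<5/8$. Let $\e'$ be the expectation tilted by $\sech^4g$ and let $r=\e'\tanh^2g$. Then
$$
A_4\,v\,G''(0)=\frac{p-2}{p-1}-v(2-6r),
$$
and it is enough to show that $v(2-6r)<3/4$. This is clear if $r\geq2/15$. Integration by parts gives $\e'g\tanh g=v(1-5r)$ and $\e'g^2=v(1-4\e'g\tanh g)$, so the Cauchy--Schwarz inequality yields $v(1-5r)(1-r)\leq r$. For $r<2/15$ this gives $v(2-6r)\leq\frac16\cdot\frac{45}{13}<\frac34$.
\qed

\noindent
\emph{Step 1.} Let $\gamma=d\kappa^24^{-p}$. Consider fixed points with $\beta\to0$ along which $\gamma$ and $q=\int z^2d\zeta$ converge. Since $d\,\e u^2=\gamma(1+q)^{p-1}+o(1)$, the law $\nu$ converges to a Gaussian law whose variance $v$ satisfies $\lim q=Q(v)$ and $\lim\gamma=\gamma_0(v)$. By (\ref{der}), $L1\to\lambda_0(v)$ uniformly, so $\lambda\to\lambda_0(v)$. For stable fixed points $\gamma$ is bounded by Lemma \ref{LemBound}, and every limit satisfies $v\leq v_*$ and $\lim\gamma\leq\gamma_*$.

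Conversely, let $\gamma\leq\gamma_1<\gamma_*$ and choose $v_1<v_*$ with $\gamma_0(v_1)>\gamma_1$. By the same central limit theorem, for small $\beta$ the map $T$ preserves the convex set $\{\int z^2d\zeta\leq Q(v_1)\}$. It has a fixed point there, which is stable for small $\beta$.

\medskip\noindent
\emph{Step 2.} Let $p\leq4$. By Theorems \ref{Th3} and \ref{ThSuf} and Lemma \ref{LemBound}, part (a) will follow if we rule out a sequence as in Step 1 with $\lambda\leq1$ and $\delta>0$. We can assume that $\delta\to\delta_0\leq1-Q(v)$. Let $R=1+|s|+|t|$ and
$$
\varsigma_\beta(x)=\gamma\bigl((1+q+x)^{p-1}-(1+q)^{p-1}\bigr),
$$
so that $\varsigma_\beta(\delta)=\frac{d\kappa^2}{4}\e(\tilde P-P)^2$ and $\varsigma_\beta\to\varsigma$. We claim that
\begin{align*}
Y&=\tfrac12(1+t^2)\,\varsigma_\beta(\delta)\,(1+O(\kappa R)),\\
Y-Y_{\rm lin}&=\tfrac12(1+t^2)\bigl(\varsigma_\beta(\delta)-\varsigma_\beta'(0)\delta\bigr)+O(\kappa\delta^2R^4).
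\end{align*}
The first line follows from (\ref{Gamma}). For the second, write the integrand in (\ref{Y}) as $(1+t^2)\kappa^2\tilde P^2/8+f(\tilde y_1,\ldots,\tilde y_{p-1})$. The quadratic part gives the main term, and $\partial_i^2\partial_j^2f=O(\kappa^3R^4)$ for $i\neq j$. Let $U_j$ replace the $j$th argument $y_j$ by $\tilde y_j$ and average it. The contribution of $f$ is obtained by applying
$$
\prod_jU_j-1-\sum_j(U_j-1)=\sum_{i<j}(U_i-1)(U_j-1)\prod_{l<i}U_l.
$$
By Taylor's formula in two variables and independence, each term has expectation $O(\kappa^3R^4\delta^2)$. Since $d=O(\kappa^{-2})$, the claim follows.

Divide (\ref{Id}) by $\delta^2$. Since $\hat\rho\to1$ and $0<\hat\nu e^{-xY}\leq1$, dominated convergence gives
$$
\frac{(1-\lambda)\delta'}{\delta^2}\to\frac{G(\delta_0)-\lambda_0\delta_0}{\delta_0^2},
$$
where the limit is $G''(0)/2$ if $\delta_0=0$. Here $\delta'/\delta\to1$. If $\delta_0>0$, we get $G(\delta_0)=\delta_0$. If $\delta_0=0$, we get $\lambda_0=1$ and $G''(0)\geq0$. Both contradict Lemma \ref{LemG}.

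\medskip\noindent
\emph{Step 3.} Let $p\geq5$. By Lemma \ref{LemG} and continuity, there exist $0<\delta<1-Q(v_*)$ and $0<v_1<v_2<v_*$ such that
\begin{equation}
\int_0^\delta\varsigma'(x)(G(x)-x)\,dx>0\quad\text{for all }v\in[v_1,v_2].
\label{pos}
\end{equation}
Let $\gamma\in[\gamma_0(v_1),\gamma_0(v_2)]$. By Step 1, a stable fixed point exists for small $\beta$. Suppose that (\ref{RS}) holds along a sequence of such parameters with $\beta\to0$. By Lemma \ref{LemNec} and Step 1, we can choose minimizers whose limiting variance $v$ lies in $[v_1,v_2]$.

In (\ref{Sigma}), let $\tilde z$ be a spin with mean $z$ with probability $\delta/(1-q)$, and $\tilde z=z$ otherwise. Then $\e(\tilde z-z)^2=\delta$, and a second order expansion gives
$$
(p-1)\alpha\,\e\Ent(e^{\tilde\theta})\to\frac{(p-1)\gamma_0}{2p}\bigl((1+q+\delta)^p-(1+q)^p\bigr)=\frac12\int_0^\delta\varsigma'(x)(1+q+x)\,dx.
$$
Next, $\tilde Z/Z=W_++W_-$, where $W_\pm=\frac12(1\pm\tanh h)e^{X_\pm}$ and $X_\pm$ is the sum of $\log(1+\xi)$ over the clauses with $J_p=\pm1$. The compound Poisson vector $(h,X_+,X_-)$ has bounded exponential moments. It converges to a Gaussian vector with independent coordinates, in which $X_\pm$ have mean $-\varsigma(\delta)$ and variance $2\varsigma(\delta)$.

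Let $W=W_++W_-$ in this limit. The Fourier formula for $\sech$ gives $4\e W_+W_-/W=1-q-G(\delta)$. By Gaussian integration by parts,
$$
\frac{\partial}{\partial\varsigma}\e W\log W=\e\frac{W_+^2+W_-^2}{W}=1-2\e\frac{W_+W_-}{W}=\frac{1+q+G(\delta)}{2}.
$$
Therefore $\Sigma$ converges to one half of the integral in (\ref{pos}), which contradicts (\ref{Sigma}). Since $\gamma\sim p4^{-p}\alpha\beta^2$, this proves part (b).
\qed

\noindent
\textbf{Remark.} For $p\leq4$, Step 1 and part (a) locate the transition at $\alpha\beta^2=4^p\gamma_*/p+o(1)$ as $\beta\to0$. Numerically, this constant is about $51$, $21$ and $24$ for $p=2,3,4$.

\begin{thebibliography}{99}
\footnotesize

\bibitem{ACO} Achlioptas, D., Coja-Oghlan, A.: Algorithmic barriers from phase transitions. Proc. 49th FOCS (2008)

\bibitem{A2} Achlioptas, D., Coja-Oghlan, A., Hahn-Klimroth, M., Lee, J., M\"uller, N., Penschuck, M., Zhou, G.: The number of satisfying assignments of random 2-SAT formulas. Random Structures Algorithms 58 (2021)

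\bibitem{AT} de Almeida, J.R.L., Thouless, D.J.: Stability of the Sherrington--Kirkpatrick solution of a spin glass model. J. Phys. A 11 (1978)

\bibitem{BCS} Biswas, R., Chen, W.-K., Sen, A.: On the replica symmetric solution in general diluted spin glasses. arXiv:2410.15599

\bibitem{BC} Bordenave, C., Caputo, P.: Large deviations of empirical neighborhood distribution in sparse random graphs. Probab. Theory Related Fields 163 (2015)

\bibitem{BCMR} Borgs, C., Chayes, J., Mossel, E., Roch, S.: The Kesten--Stigum reconstruction bound is tight for roughly symmetric binary channels. arXiv:math/0604366

\bibitem{CC} Chatterjee, A., Coja-Oghlan, A., Greenhill, C., Pfenninger, V., Rolvien, M., Zakharov, P., Zampetakis, K.: The random $k$-SAT Gibbs uniqueness threshold revisited. arXiv:2506.01359

\bibitem{Chen} Chen, W.-K.: On the Almeida--Thouless transition line in the Sherrington--Kirkpatrick model with centered Gaussian external field. arXiv:2103.04802

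\bibitem{CKPZ} Coja-Oghlan, A., Krzakala, F., Perkins, W., Zdeborov\'a, L.: Information-theoretic thresholds from the cavity method. Adv. Math. 333 (2018)

\bibitem{CMR} Coja-Oghlan, A., M\"uller, N., Ravelomanana, J.B.: Belief Propagation on the random $k$-SAT model. arXiv:2011.02303

\bibitem{DSS} Ding, J., Sly, A., Sun, N.: Proof of the satisfiability conjecture for large $k$. Ann. of Math. 196 (2022)

\bibitem{EKPS} Evans, W., Kenyon, C., Peres, Y., Schulman, L.J.: Broadcasting on trees and the Ising model. Ann. Appl. Probab. 10 (2000)

\bibitem{FL} Franz, S., Leone, M.: Replica bounds for optimization problems and diluted spin systems. J. Statist. Phys. 111 (2003)

\bibitem{Gu} Gu, Y.: Exact reconstruction thresholds on hypertrees over a symmetric binary alphabet. arXiv:2606.21699

\bibitem{GT} Guerra, F., Toninelli, F.L.: The high temperature region of the Viana--Bray diluted spin glass model. J. Statist. Phys. 115 (2004)

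\bibitem{HLY} He, K., Li, Z., Yang, K.: Condensation and counting in random $k$-SAT. arXiv:2612.43793

\bibitem{Lop} Lopatto, P.: Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model. arXiv:2604.11921

\bibitem{MRS} Montanari, A., Ricci-Tersenghi, F., Semerjian, G.: Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. arXiv:0802.3627

\bibitem{MS} Montanari, A., Shah, D.: Counting good truth assignments of random $k$-SAT formulae. arXiv:cs/0607073

\bibitem{MSS} Mossel, E., Sly, A., Sohn, Y.: Exact phase transitions for stochastic block models and reconstruction on trees. arXiv:2212.03362

\bibitem{MSch} Mourrat, J.-C., Schertzer, A.: On the local nature of the de Almeida--Thouless line for mixed $p$-spin glasses. arXiv:2602.04383

\bibitem{OAI} OpenAI: The M\'ezard--Parisi formula for diluted spin glasses. Preprint, github.com/openai/math (2026)

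\bibitem{P} Panchenko, D.: On the replica symmetric solution of the $K$-sat model. Electron. J. Probab. 19 (2014)

\bibitem{Plarge} Panchenko, D.: On the $K$-sat model with large number of clauses. arXiv:1608.06256

\bibitem{PMP} Panchenko, D.: The M\'ezard--Parisi formula. arXiv:2610.39545

\bibitem{PT} Panchenko, D., Talagrand, M.: Bounds for diluted mean-fields spin glass models. Probab. Theory Related Fields 130 (2004)

\bibitem{Sly} Sly, A.: Reconstruction for the Potts model. Ann. Probab. 39 (2011)

\bibitem{TKsat} Talagrand, M.: The high temperature case for the random $K$-sat problem. Probab. Theory Related Fields 119 (2001)

\bibitem{SG2} Talagrand, M.: Mean Field Models for Spin Glasses, Volume I. Springer (2011)

\bibitem{Ton} Toninelli, F.L.: About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. Europhys. Lett. 60 (2002)

\end{thebibliography}
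\end{document}
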